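# Efficiency Bounds and Sharp Adaptation for Nonlinear Integral Functionals of a Density below the Root-$n$ Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** When a density on $[0,1]^d$ has Hölder smoothness $\beta<d/4$, the functional $\int T(f)\,d\mu$ cannot be estimated at the root-$n$ rate, and only the order of the risk has been known. We find the exact asymptotic risk for every $\beta<\min(1,d/4)$ and every $C^4$ function $T$ whose second derivative does not vanish. The problem converges to a universal Gaussian one: estimating the trace of a covariance operator observed in white noise. This gives a local asymptotic minimax theorem in which a weighted norm of $T''(f)$ replaces the efficient standard deviation. The bound is attained, but not by any U-statistic of order at most three. We also find the exact price of not knowing the smoothness. One estimator pays this price for all exponents and radii at once, and in dimension at most three it can also be efficient in the root-$n$ range.

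## Introduction

Let $X_1,\dots,X_n$ be i.i.d. with density $f$ on $[0,1]^d$, and let $\phi(f)=\int T(f)\,d\mu$, where $\mu$ is Lebesgue measure. The Shannon, Rényi and Tsallis entropies are determined by functionals of this form. Over a Hölder ball of exponent $\beta$, the minimax mean squared error has order $n^{-1}$ for $\beta\ge d/4$ and $n^{-8\beta/(4\beta+d)}$ for $\beta<d/4$. This elbow was established in the work of Bickel and Ritov (1988), Birgé and Massart (1995) and Kerkyacharian and Picard (1996). The estimators attaining it are U-statistics of order two or three, the prototypes of the higher order influence function estimators of Robins et al. (2008) and Tchetgen et al. (2008).

Below the elbow, ignorance of $\beta$ costs a power of $\log n$. For quadratic functionals see Efromovich and Low (1996), Laurent and Massart (2000), Giné and Nickl (2008) and Cleanthous et al. (2024). Mukherjee, Tchetgen Tchetgen and Robins (2015) treated general $T$ by a variant of Lepski's method, with an arbitrarily small loss in the exponent of the logarithm. Liu et al. (2021) obtained adaptive rates in further models.

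All of these results concern rates. Above the elbow much more is known: there is an information bound, and efficient estimators attain it (Laurent, 1996). No such bound has been available below the elbow. Mukherjee et al. (2015, Section 8) ask how adaptive procedures compare in their asymptotic mean squared error, which rates alone cannot decide.

The closest exact results concern quadratic functionals in Gaussian white noise, over bodies defined by the sizes of Fourier or wavelet coefficients. Donoho and Nussbaum (1990) found the minimax risk among *quadratic* estimators, and Klemelä (2006) found sharp adaptive constants. Exact results for testing in that setting are in Ermakov (1990) and Ingster and Suslina (2003). Those arguments work one coordinate at a time, which the Hölder constraint does not permit. They also cannot be imported by Le Cam equivalence, which fails at this smoothness (Brown and Zhang, 1998). To our knowledge, the exact minimax risk below the elbow was unknown even for $\int f^2d\mu$.

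This paper makes three contributions.

1. We prove a local asymptotic minimax theorem below the elbow, over all estimators, and show that the bound is attained (Theorem 4.1).
2. We prove that U-statistics of order at most three miss the bound by a fixed factor (Theorem 5.1).
3. We construct an estimator that is sharply adaptive to both the exponent and the radius, and prove the matching lower bound (Theorems 6.1 and 7.1).

Section 1 explains the idea and Section 2 fixes notation. Section 3 reduces the problem to block statistics. Sections 4 and 5 treat known smoothness, and Sections 6 and 7 treat adaptation. Section 8 discusses limitations. Proofs are in the Appendix.

## 1. The Limit Problem and Heuristics of the Main Idea

Cut the sample space into cubes of side $h$, with $h^{-d}\gg n$, and write $f=f_0+g$, where $g$ oscillates within cubes. The data cannot reveal even the sign of $g$ on a given cube. Once the signs are averaged out, the likelihood depends to first order only on the average $\Gamma$ of the rescaled tensors $g\otimes g$. Summing over cubes, we effectively observe $\Gamma$ in Gaussian white noise. Meanwhile $\phi(f)-\phi(f_0)\approx\frac12\int T''(f_0)g^2$ is a multiple of the trace of $\Gamma$. So a nonlinear functional of a density becomes a linear functional on a convex set of covariances.

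Two steps make this exact. First, we let the side vary in space, with $h^{2\beta+d}$ proportional to $T''(f)f^2$. The average of cubes that is most informative about $\Gamma$ is then also the average that defines the functional.

Second, lower bounds use pieces that can be glued together freely, whereas an estimator must handle every Hölder function. Simply subtracting local means and cutting off would inflate the Hölder constant. We instead average high-pass filters over many scales. The resulting linear map produces gluable pieces without increasing the noise, and it almost preserves the Hölder constant (Lemma 3.3).

Several ingredients are borrowed. Viewing a quadratic functional as linear in squared coordinates is the device of Donoho and Nussbaum (1990). Random signs on blocks go back to Ingster, the scaling arguments to Donoho and Low (1992), and the analysis of U-statistics by binning to Robins et al. (2016). Other debts are noted where they arise.

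## 2. Notation

### 2.1. Densities and functionals

Put $\Omega=[0,1]^d$ and $[g]_\beta=\sup_{x\ne y}|g(x)-g(y)|/|x-y|^\beta$. Fix known constants $0<M_*<1<M^*$. Let $H(\beta,L)$ be the set of densities on $\Omega$ with $M_*\le f\le M^*$ and $[f]_\beta\le L$. Throughout, $T\in C^4[M_*,M^*]$ and $T''>0$. The case $T''<0$ follows by changing sign.

Let $\bar\beta=\min(1,d/4)$. For $0<\beta\le\bar\beta$ set
$$s=\frac\beta d,\qquad \gamma=\frac{2s}{1+4s},\qquad K=n^{2/(1+4s)},$$
so that $K^{-2s}=\sqrt K/n=n^{-2\gamma}$. The quantity that replaces the efficient standard deviation is
$$J(f)=2^{\gamma}L^{2-4\gamma}I(f)^{1-\gamma},\qquad I(f)=\int\Big(\tfrac12T''(f)\,f^{2\gamma}\Big)^{1/(1-\gamma)}d\mu .$$

Asymptotic statements are for fixed $(\beta,L)$ and are uniform over $f\in H(\beta,L)$. We write $x_n\sim y_n$ when the ratio tends to one. A quantity is *negligible* if it is $O(n^{-M})$ for every $M$. We put $\ell=\log\log n$.

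### 2.2. The limit problem

Let $\mathcal G$ consist of the functions $g$ on $\Omega$ with
$$[g]_\beta\le1,\qquad \int g=0,\qquad |g(x)|\le\tfrac12\operatorname{dist}(x,\partial\Omega)^\beta .$$
Let $\mathbb H$ be the Hilbert space of symmetric kernels in $L_2(\Omega^2)$, with norm $\|\cdot\|$. We identify kernels with operators. Let $\mathcal K\subset\mathbb H$ be the convex hull of $\{g\otimes g:g\in\mathcal G\}$, and put $\operatorname{tr}\Gamma=\int\Gamma(x,x)\,dx\in[0,1]$.

With $W$ an isonormal Gaussian process on $\mathbb H$, we observe
$$Y(q)=\langle q,\Gamma\rangle+\epsilon W(q),\qquad q\in\mathbb H. \tag{2.1}$$
Let $\mathcal R(\epsilon)$ be the minimax mean squared error for $\operatorname{tr}\Gamma$ over $\Gamma\in\mathcal K$. Define
$$\mathfrak m_\beta^2=\sup_{\epsilon>0}\frac{\mathcal R(\epsilon)}{\epsilon^{4\gamma}},\qquad \mathfrak a_\beta=\sup_{\Gamma\in\mathcal K\setminus\{0\}}\frac{\operatorname{tr}\Gamma}{\|\Gamma\|^{2\gamma}} .$$
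Both constants depend only on $(\beta,d)$, and both are positive and finite (Lemma C.1).

## 3. Reduction to Block U-Statistics

Let $n_1=n/\log n$. By using a Poisson$(n-n_1)$ number of observations and marking them at random, we obtain three independent Poisson processes with intensities $n_1f$, $n_1f$ and $(n-3n_1)f$. The probability of running out of data is negligible. Estimates of $\phi(f)$ are truncated to $[\min T,\max T]$, so events of negligible probability may be ignored. Auxiliary randomness can be removed at the end by conditional expectation.

From the first process form a histogram $\hat f$ on $\asymp\sqrt n$ dyadic *pilot cubes*, truncated to $[M_*,M^*]$. By Bernstein's inequality, $\|\hat f-f\|_\infty\lesssim n^{-s/2}$ outside a negligible event. We condition on such a pilot and put
$$w=\tfrac12T''(\hat f),\qquad S(f)=\int wf^2d\mu .$$

**Lemma 3.1.** *There is an estimator $\hat\Psi$, computed from $\hat f$ and the second process and not depending on $(\beta,L)$, with the following property. For every $\beta\le\bar\beta$ and $L$, outside a negligible event,*
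$$|\hat\Psi-\{\phi(f)-S(f)\}|\lesssim n^{-2\gamma-s^2/2}+n^{-1/2}e^{\sqrt{\log n}} .$$

It remains to estimate $S(f)$ from the third process. We write its intensity as $nf$, which changes no asymptotic statement.

For $ne^{\sqrt{\log n}}\le k\le n^2e^{-\sqrt{\log n}}$, define $\beta(k)$ by $k=n^{2d/(4\beta(k)+d)}$. Divide each pilot cube into the smallest number of congruent cubes of side at most
$$k^{-1/d}(w\hat f^2)^{1/(2\beta(k)+d)} .$$
Call these cubes *blocks*. A block $b=x_b+h_b\Omega$ has volume $|b|\asymp1/k$. Write $w_b$ and $\hat f_b$ for the values of $w$ and $\hat f$ on $b$, and $f^b(x)=f(x_b+h_bx)$. For bounded $q\in\mathbb H$ define
$$U_k(q)=\sum_b\frac{w_b}{n^2|b|}\sum_{i\ne j:\,X_i,X_j\in b}q\Big(\frac{X_i-x_b}{h_b},\frac{X_j-x_b}{h_b}\Big),\qquad \sigma_k^2=\frac2{n^2}\sum_bw_b^2\hat f_b^2\asymp\frac k{n^2}.$$
Then
$$\mathbb E U_k(q)=\sum_bw_b|b|\langle f^b,qf^b\rangle,\qquad S(f)=\sum_bw_b|b|\,\|f^b\|_2^2. \tag{3.1}$$

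**Lemma 3.2.** *Uniformly over $k$ in the above range:*

(a) $\operatorname{Var}U_k(q)=\sigma_k^2\|q\|^2\{1+O(e^{-\sqrt{\log n}})\}$.

(b) *For fixed bounded $q_1,\dots,q_m$, the vector with entries $\{U_k(q_i)-\mathbb EU_k(q_i)\}/\sigma_k$ is asymptotically centered normal with covariances $\langle q_i,q_j\rangle$.*

(c) *If $\|q\|\ge1$, $\|q\|_\infty\le\ell$ and $1\le\tau\le3\sqrt{\log n}$, then*
$$\mathbb E\big(|U_k(q)-\mathbb EU_k(q)|-\tau\sigma_k\|q\|\big)_+^2\lesssim\sigma_k^2\|q\|^2e^{-\tau^2/2}.$$

Put $\Lambda_k=L^2\sum_bw_b|b|h_b^{2\beta}$ and $\epsilon_k=\sigma_k/\Lambda_k$. Suppose $\beta<\bar\beta$ and $k$ is within a power of $\log n$ of $K$. Then $\beta(k)\to\beta$, and $h_b\sim k^{-1/d}(\frac12T''(f)f^2)^{1/(2\beta+d)}$ on $b$. Substituting gives $\Lambda_k\sim L^2I(f)k^{-2s}$ and $\sigma_k^2\sim2I(f)k/n^2$. Hence
$$\epsilon_k\sim\frac{\sqrt2\,k^{2s+1/2}}{nL^2\sqrt{I(f)}},\qquad \Lambda_k\epsilon_k^{2\gamma}\sim J(f)\,n^{-2\gamma}. \tag{3.2}$$

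The next lemma connects arbitrary Hölder functions with $\mathcal G$.

**Lemma 3.3.** *Fix $\beta<1$ and $\delta\in(0,1)$. For all sufficiently small $\epsilon$ there are a linear contraction $A$ of $L_2(\Omega)$, with $A^*$ bounded on $L_\infty$, and a bounded kernel $B\in\mathbb H$, with $\epsilon\|B\|\le\delta\epsilon^{2\gamma}$, such that every $g$ with $[g]_\beta\le1$ satisfies*
$$Ag\in\mathcal G,\qquad \big|\,\|g\|_2^2-\langle g,Bg\rangle-(1+\delta)^2\|Ag\|_2^2\,\big|\le\delta\epsilon^{2\gamma}.$$
*Moreover $A1=0$ and $B1=1$.*

## 4. Exact Minimax Estimation of $\int T(f)\,d\mu$

**Theorem 4.1.** *Let $0<\beta<\bar\beta$ and $L>0$. Then $\epsilon^{-4\gamma}\mathcal R(\epsilon)\to\mathfrak m_\beta^2$ as $\epsilon\to0$. For every set $V$ that is open in the supremum norm and meets $H(\beta,L)$,*
$$\lim_{n\to\infty}\ \inf_{\hat\phi}\ \sup_{f\in V\cap H(\beta,L)}\frac{n^{4\gamma}\,\mathbb E_f\{\hat\phi-\phi(f)\}^2}{J(f)^2}=\mathfrak m_\beta^2 .$$

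A sequence that attains the bound on the whole ball attains it on every $V$. Taking $V$ around a maximizer of $J$ shows that
$$\inf_{\hat\phi}\sup_{f\in H(\beta,L)}\mathbb E_f\{\hat\phi-\phi(f)\}^2\sim\mathfrak m_\beta^2\max_{f\in H(\beta,L)}J(f)^2\;n^{-8\beta/(4\beta+d)} .$$

For $\int f^2d\mu$, Jensen's inequality shows that the uniform density is least favorable, and $\max J^2=4^\gamma L^{4d/(4\beta+d)}$. For Shannon entropy,
$$J(f)=2^{\gamma-1}L^{2-4\gamma}\Big(\int f^{-d/(2\beta+d)}d\mu\Big)^{1-\gamma}.$$

The optimal estimator applies a nearly minimax rule for (2.1) to finitely many of the statistics $U_k(q)$. It is given in (A.1).

## 5. Inefficiency of U-Statistics

The rule just mentioned has to be nonlinear.

**Theorem 5.1.** *In the setting of Theorem 4.1 there is $c=c(\beta,d)>0$ such that every sequence $\hat\phi_n$ of U-statistics of order at most three, with square integrable kernels that may depend on $n$, satisfies*
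$$\liminf_{n\to\infty}\ \sup_{f\in V\cap H(\beta,L)}\frac{n^{4\gamma}\,\mathbb E_f\{\hat\phi_n-\phi(f)\}^2}{J(f)^2}\ge\mathfrak m_\beta^2+c .$$

The proof uses only densities that converge uniformly to a fixed Lipschitz density $f_0$. The loss therefore remains even if the kernel is built with knowledge of $f_0$, which plays the role of an ideal preliminary estimate. Cai and Low (2005) showed that quadratic estimators can have the wrong rate over sparse classes. Here U-statistics have the right rate and are still inefficient. The improvement is in the spirit of Sacks and Strawderman (1982).

## 6. Sharp Adaptive Estimation of $\int T(f)\,d\mu$

Fix $\beta^*\in(0,\bar\beta]$, the smoothness at which we are unwilling to lose anything. Let $s^*,\gamma^*,K^*$ be the corresponding values. For $\beta<\beta^*$ put
$$\lambda_n=4(\gamma^*-\gamma)\log n,\qquad \omega_n(f)=\mathfrak a_\beta J(f)\Big(\frac{2\lambda_n}{n^2}\Big)^{\gamma}.$$

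Let $\mathcal Q$ be a sequence of bounded kernels that is dense in $\{q\in\mathbb H:q1=1\}$ and starts with the constant kernel $\mathbf 1$. Let $\mathcal Q_n$ contain those of its first $\lceil\ell\rceil$ members that satisfy $\|q\|_\infty\le\ell$. Let $k$ range over the geometric grid with ratio $1+1/\ell$ that starts at $k_0=K^*e^{\sqrt{\log n}}$ and stays below $n^2e^{-\sqrt{\log n}}/\ell$. Set
$$\tau_k^2=2\log(k/K^*)+2(\log n)^{3/4},$$
$$\tilde S=\max_{k}\ \max_{q\in\mathcal Q_n}\ \min\big\{U_k(q)-\tau_k\sigma_k\|q\|,\ U_{\ell k}(\mathbf 1)\big\}. \tag{6.1}$$

The penalized maximum follows Laurent and Massart (2000). Their projection statistics are all biased downward. The optimal kernels for a Hölder ball need not be, and the second entry of the minimum corrects for this.

Let $\tilde\phi$ be the truncation of $\hat\Psi+\tilde S$, and let $t_n=n^{-2\gamma^*}\exp\{(\log n)^{2/3}\}$. Given any benchmark estimator $\check\phi$, let $\hat\phi$ be the point of $[\tilde\phi-t_n,\tilde\phi+t_n]$ nearest to $\check\phi$. The construction does not use $\beta$ or $L$.

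**Theorem 6.1.** *For every $L>0$ the following hold.*

(a) *For every $\beta\in(0,\beta^*)$,*
$$\limsup_{n\to\infty}\sup_{f\in H(\beta,L)}\frac{\mathbb E_f\{\hat\phi-\phi(f)\}^2}{\omega_n(f)^2}\le1 .$$

(b) *Uniformly over $H(\beta^*,L)$, the risk of $\hat\phi$ is at most $n^{-4\gamma^*+o(1)}$, and*
$$\mathbb E_f\{\hat\phi-\phi(f)\}^2\le\mathbb E_f\{\check\phi-\phi(f)\}^2+o(n^{-4\gamma^*}).$$

If $\beta^*<\bar\beta$, the benchmark may be the exactly minimax estimator of Theorem 4.1. If $d\le3$ and $\beta^*=d/4$, the remainder in (b) is $o(1/n)$, so an efficient benchmark stays efficient.

In the setting of Mukherjee et al. (2015), take $d=1$ and $\beta^*=1/4$. The risk bound for every $\beta<1/4$ is then
$$\omega_n(f)^2=\mathfrak a_\beta^2\,J(f)^2\Big(\frac{2(1-4\beta)}{1+4\beta}\cdot\frac{\log n}{n^2}\Big)^{4\beta/(1+4\beta)} .$$

## 7. Adaptation Lower Bound for Estimation of $\int T(f)\,d\mu$

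**Theorem 7.1.** *Suppose that $\mathbb E_{f_0}\{\hat\phi-\phi(f_0)\}^2\le n^{-4\gamma^*+o(1)}$ for each fixed Lipschitz density $f_0$ with values in $[M_*,M^*]$. Then for every $\beta<\beta^*$, every $L>0$ and every open $V$ meeting $H(\beta,L)$,*
$$\liminf_{n\to\infty}\ \sup_{f\in V\cap H(\beta,L)}\frac{\mathbb E_f\{\hat\phi-\phi(f)\}^2}{\omega_n(f)^2}\ge1 .$$

The estimator of Theorem 6.1 satisfies the hypothesis, so $\omega_n$ is exact.

The proof is a constrained risk argument in the sense of Brown and Low (1996). The usual chi-square calculation would give $\lambda_n$ in place of $2\lambda_n$, so we use a moment of the likelihood ratio of order close to one. The dependence on $\gamma^*-\gamma$ has a counterpart in pointwise estimation (Tsybakov, 1998).

## 8. Discussions

The constants $\mathfrak m_\beta$ and $\mathfrak a_\beta$ are defined by variational problems, and we have no closed form for either. They are common to all $T$, $f$ and $L$, so the relative difficulty of two functionals, or of two densities, is given explicitly by $J$.

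The condition $\beta<1$ is no restriction below the elbow when $d\le4$. The range $1\le\beta<d/4$ in higher dimensions is not treated, and neither are functions $T$ whose second derivative vanishes somewhere. The procedures are asymptotic and have not been tuned for practical use. It would be interesting to find the analogous bound for the bilinear functionals of causal inference, where the limit parameter should be a cross-covariance.

## Appendix A. Proof of Theorems

All three lower bounds use the same priors. Given $V$, choose a Lipschitz density $f_0\in V$ with $M_*<f_0<M^*$ and $[f_0]_\beta<L$. To obtain one, take a member of $V\cap H(\beta,L)$, extend it by projection onto $\Omega$, and mollify. Then add a small constant to restore unit mass and mix slightly with the uniform density.

Fix $L'\in([f_0]_\beta,L)$ and a value of $k$ within a power of $\log n$ of $K$. Construct the blocks, $\Lambda_k$ and $\epsilon_k$ with $L'$ in place of $L$, and with the averages of $f_0$ over pilot cubes in place of $\hat f$.

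For $\Gamma=\sum_i\alpha_ig_i\otimes g_i\in\mathcal K$, let $G_b$ be i.i.d., equal to $\pm g_i$ with probability $\alpha_i/2$ each. Let $\pi_\Gamma$ be the law of
$$f=f_0+\sum_bL'h_b^\beta\,G_b\Big(\frac{\cdot-x_b}{h_b}\Big)1_b .$$
Put $\mu_b=nL'^2h_b^{2\beta}|b|/\hat f_b$.

**Lemma A.1.**

(a) *For large $n$, all these $f$ lie in $H(\beta,L)$, and $\|f-f_0\|_\infty=O(k^{-s})$.*

(b) *$\{\phi(f)-\phi(f_0)\}/\Lambda_k-\operatorname{tr}\Gamma\to0$ in $L_2(\pi_\Gamma)$, uniformly in $\Gamma$.*

(c) *$\frac12\sum_b\mu_b^2\sim\epsilon_k^{-2}$.*

(d) *For a Poisson process of intensity $n'f$ with $n'\sim n$, the likelihood ratio of the $\pi_\Gamma$-mixture to $f_0$ is $\mathcal L_\Gamma=\prod_b(1+\xi_b^\Gamma)$. Under $f_0$ the $\xi_b^\Gamma$ are centered and independent over $b$, and*
$$\epsilon_k^2\sum_b\mathbb E\,\xi_b^\Gamma\xi_b^{\Gamma'}\to\langle\Gamma,\Gamma'\rangle,\qquad \epsilon_k^2\sum_b\mathbb E|\xi_b^\Gamma|^3\to0 .$$

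A truncated estimator based on $n$ observations can be applied to the first $n$ points of a Poisson process with $n'=n+n^{2/3}$. Its risk changes negligibly. So Theorems 4.1 and 7.1 may be proved in the Poisson model. In each lower bound we finally let $L'\uparrow L$, and we use that $J(f)/J(f_0)\to1$ on the support of the priors.

### Proof of Theorem 4.1

*Lower bound.* Fix $\epsilon>0$, and use (3.2) to choose $k\asymp K$ with $\epsilon_k\to\epsilon$. Take a prior with weights $\alpha_i$ on finitely many points $\Gamma_i\in\mathcal K$.

By Lemma A.1(d), Lyapunov's condition holds. So the sums $\sum_b\xi_b^{\Gamma_i}$ converge jointly in law to $W(\Gamma_i)/\epsilon$, and $\sum_b(\xi_b^{\Gamma_i})^2\to\|\Gamma_i\|^2/\epsilon^2$ in probability. Expanding the logarithm,
$$(\log\mathcal L_{\Gamma_i})_i\Rightarrow\Big(\frac{W(\Gamma_i)}{\epsilon}-\frac{\|\Gamma_i\|^2}{2\epsilon^2}\Big)_i .$$
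These are the log likelihood ratios of (2.1).

The Bayes risk for $\operatorname{tr}\Gamma$ equals $\mathbb E_{f_0}\min_t\sum_i\alpha_i\mathcal L_{\Gamma_i}(t-\operatorname{tr}\Gamma_i)^2$. The integrand is a nonnegative continuous function of the likelihood ratios. Hence the lower limit of this risk is at least the Bayes risk in (2.1).

Apply this to the estimator $\{\hat\phi-\phi(f_0)\}/\Lambda_k$. By Lemmas A.1(b) and C.1(b), the minimax risk over $V\cap H(\beta,L)$ is at least $\Lambda_k^2\{\mathcal R(\epsilon)-o(1)\}$. By (3.2), the lower limit of the normalized risk is at least $\epsilon^{-4\gamma}\mathcal R(\epsilon)$. Since $\epsilon$ is arbitrary, it is at least $\mathfrak m_\beta^2$.

*Upper bound.* Fix $\delta$ and a small $\epsilon$, and take $A,B$ from Lemma 3.3. Lemma C.1(b) gives bounded orthonormal kernels $q_1,\dots,q_m$ and a Lipschitz function $\psi:\mathbb R^m\to[0,1]$ such that the rule $\psi(Y(q_1),\dots,Y(q_m))$ has maximal risk at most $\mathcal R(\epsilon)+\delta\epsilon^{4\gamma}$.

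Choose $k$ by $\sqrt2k^{2s+1/2}=\epsilon nL^2\sqrt{I(\hat f)}$, so that $\epsilon_k\to\epsilon$. Since $A$ is a contraction, the Gram matrix $\Sigma$ of the bounded kernels $A^*q_iA$ is dominated by the identity $\mathrm{Id}$. Draw an independent $\zeta\sim N(0,\mathrm{Id}-\Sigma)$ and set
$$Z_i=\frac{U_k(A^*q_iA)}{\Lambda_k}+\epsilon\zeta_i,\qquad \hat\phi=\hat\Psi+U_k(B)+(1+\delta)^2\Lambda_k\psi(Z). \tag{A.1}$$

The functions $g_b=f^b/(Lh_b^\beta)$ satisfy $[g_b]_\beta\le1$, and the weights $p_b=L^2w_b|b|h_b^{2\beta}/\Lambda_k$ sum to one. Therefore
$$\Gamma_f=\sum_bp_b\,Ag_b\otimes Ag_b\in\mathcal K .$$
By (3.1) and Lemma 3.3, $\mathbb EZ_i=\langle q_i,\Gamma_f\rangle$ and
$$\big|S(f)-\mathbb EU_k(B)-(1+\delta)^2\Lambda_k\operatorname{tr}\Gamma_f\big|\le\delta\Lambda_k\epsilon^{2\gamma}.$$

By Lemma 3.2(b), $Z-\mathbb EZ\Rightarrow N(0,\epsilon^2\mathrm{Id})$ uniformly in $f$. As $\psi$ is bounded and Lipschitz,
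$$\mathbb E\{\psi(Z)-\operatorname{tr}\Gamma_f\}^2\le\mathcal R(\epsilon)+\delta\epsilon^{4\gamma}+o(1).$$
The standard deviation of $U_k(B)$ is at most $\{\delta+o(1)\}\Lambda_k\epsilon^{2\gamma}$. The error of $\hat\Psi$ is $o(n^{-2\gamma})$. By (3.2), the root mean squared error of (A.1), divided by $J(f)n^{-2\gamma}$, is at most
$$(1+\delta)^2\{\epsilon^{-4\gamma}\mathcal R(\epsilon)+\delta\}^{1/2}+2\delta+o(1).$$

Let $\epsilon\to0$ along a suitable sequence and then let $\delta\to0$. The upper limit of the normalized minimax risk is at most $\liminf_{\epsilon\to0}\epsilon^{-4\gamma}\mathcal R(\epsilon)\le\mathfrak m_\beta^2$. Together with the lower bound, this proves both assertions. ∎

### Proof of Theorem 5.1

Let $\mathcal R^{\rm aff}(\epsilon)$ be the minimax risk in (2.1) among affine rules $t_0+Y(q)$.

**Lemma A.2.** *There is $c(\beta,d)>0$ such that $\mathcal R^{\rm aff}(\epsilon)\ge\mathcal R(\epsilon)+c\,\epsilon^{4\gamma}$ for all small $\epsilon$.*

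By this lemma and Theorem 4.1, it suffices to bound the maximal risk below by $\Lambda_k^2\{\mathcal R^{\rm aff}(\epsilon)-o(1)\}$ when $\epsilon_k\to\epsilon$. We work with the i.i.d. sample.

Write $\hat\phi_n$ as a U-statistic with a symmetric kernel $u$ of order three, and put $u_f(x,y)=3\int u(x,y,z)f(z)\,dz$. Let $\Pi$ be the projection of $L_2(\Omega)$ onto the functions with integral zero. Let $v_b(f)=\Pi u_f^b\Pi$, where $u_f^b$ is the restriction of $u_f$ to $b\times b$, rescaled to $\Omega^2$. Write $v_b=v_b(f_0)$.

The mean of $\hat\phi_n$ is a cubic polynomial in $f-f_0$, and its quadratic part has kernel $u_{f_0}$. Under $\pi_\Gamma$, the odd terms and the terms involving two different blocks average to zero. Therefore
$$\int\mathbb E_f\hat\phi_n\,d\pi_\Gamma=\mathbb E_{f_0}\hat\phi_n+\Lambda_k\langle\bar q,\Gamma\rangle,\qquad \bar q=\frac1{n\Lambda_k}\sum_b\mu_b\hat f_b|b|\,v_b .$$

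The second order term of the Hoeffding decomposition gives
$$\operatorname{Var}_f\hat\phi_n\ge\binom n2^{-1}\inf_{a}\iint\{u_f(x,y)-a(x)-a(y)\}^2f(x)f(y)\,dx\,dy\ge\frac{2-o(1)}{n^2}\sum_b\hat f_b^2|b|^2\|v_b(f)\|^2 .$$
The last step keeps only the sets $b\times b$ and minimizes on each separately. The map $f\mapsto v_b(f)$ is linear, and $\pi_\Gamma$ has mean $f_0$. So Jensen's inequality, the Cauchy–Schwarz inequality and Lemma A.1(c) give
$$\int\operatorname{Var}_f\hat\phi_n\,d\pi_\Gamma\ge\frac{2-o(1)}{n^2}\sum_b\hat f_b^2|b|^2\|v_b\|^2\ge\{1-o(1)\}\Lambda_k^2\epsilon^2\|\bar q\|^2 .$$

Put $t_0=\{\mathbb E_{f_0}\hat\phi_n-\phi(f_0)\}/\Lambda_k$. By Lemma A.1(b), the average risk under $\pi_\Gamma$ is at least
$$\Lambda_k^2\Big[\{t_0+\langle\bar q,\Gamma\rangle-\operatorname{tr}\Gamma+o(1)\}^2+\{1-o(1)\}\epsilon^2\|\bar q\|^2\Big],$$
uniformly in $\Gamma$. Taking the supremum over $\Gamma$ completes the proof. ∎

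### Proof of Theorem 6.1

**Lemma A.3.** *For $\beta<\bar\beta$ and $\delta>0$ there are $\epsilon>0$ and $q\in\mathcal Q$ with*
$$\sup_{[g]_\beta\le1}\{\|g\|_2^2-\langle g,qg\rangle\}+\epsilon\|q\|\le(1+\delta)\,\mathfrak a_\beta\,\epsilon^{2\gamma}.$$

Let $f\in H(\beta,L)$ with $\beta\le\beta^*$, and write $S=S(f)$. If $q1=1$, then $\|q\|\ge1$, and $\|f^b\|_2^2-\langle f^b,qf^b\rangle$ is unchanged when $f^b$ is centered. Hence (3.1) gives
$$|\mathbb EU_k(q)-S|\lesssim\|q\|k^{-2s},\qquad \mathbb EU_k(\mathbf 1)\le S. \tag{A.2}$$

*Overestimation.* For $k\le K$, bound the minimum in (6.1) by its second entry. By (A.2) and Lemma 3.2(a), these values of $k$ contribute at most
$$\sum_{k\le K}\operatorname{Var}U_{\ell k}(\mathbf 1)\lesssim\ell^2K/n^2=\ell^2n^{-4\gamma}$$
to $\mathbb E(\tilde S-S)_+^2$.

For $k>K$ we have $k^{-2s}\lesssim\sigma_k$, so $\mathbb EU_k(q)-S\le C\sigma_k\|q\|$. Lemma 3.2(c), applied with $\tau=\tau_k-C$, gives
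$$\mathbb E\big(U_k(q)-\tau_k\sigma_k\|q\|-S\big)_+^2\lesssim\ell^2\frac k{n^2}e^{-\tau_k^2/2+C\tau_k}\le\ell^2n^{-4\gamma^*}e^{-(\log n)^{3/4}+3C\sqrt{\log n}} .$$
There are $O(\ell^2\log n)$ pairs $(k,q)$, so their total is $o(n^{-4\gamma^*})$.

Thus $\mathbb E(\tilde S-S)_+^2=o(\omega_n^2)$ when $\beta<\beta^*$. When $\beta=\beta^*$, no grid point satisfies $k\le K$, and $\mathbb E(\tilde S-S)_+^2=o(n^{-4\gamma^*})$.

*Underestimation for $\beta<\beta^*$.* Take $(\epsilon,q)$ from Lemma A.3. For large $n$, $q\in\mathcal Q_n$. By (3.2) there is a grid point $k\asymp(n^2/\log n)^{1/(1+4s)}$ with $\tau_k\epsilon_k\to\epsilon$. For this point $\tau_k^2\sim2\log(K/K^*)=2\lambda_n$.

Apply Lemma A.3 to the functions $f^b/(Lh_b^\beta)$. With (3.1) and (3.2), this gives
$$S-\mathbb EU_k(q)+\tau_k\sigma_k\|q\|\le\{1+\delta+o(1)\}\,\mathfrak a_\beta\Lambda_k\epsilon^{2\gamma}=\{1+\delta+o(1)\}\,\omega_n(f).$$
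The standard deviations of $U_k(q)$ and $U_{\ell k}(\mathbf 1)$ are $O(\omega_n\sqrt{\ell/\log n})$. The bias of the latter is $O(\ell^{-2s}\omega_n)$. Consequently
$$\{\mathbb E(S-\tilde S)_+^2\}^{1/2}\le\{1+\delta+o(1)\}\,\omega_n(f).$$
Both $t_n$ and the error of $\hat\Psi$ are $o(\omega_n)$, and $\delta$ is arbitrary. This proves (a).

*Underestimation for $\beta=\beta^*$.* Use the pair $(k_0,\mathbf 1)$. The two biases, the penalty and $\sigma_{\ell k_0}\sqrt{\log n}$ are all $o(t_n)$. Lemma 3.2(c) with $\tau=2\sqrt{\log n}$ therefore gives $\mathbb E(S-\tilde S-t_n/2)_+^2=o(n^{-4\gamma^*})$.

The error of $\hat\Psi$ is also $o(t_n)$. Combining this with the overestimation bound,
$$\mathbb E\big(|\tilde\phi-\phi(f)|-t_n\big)_+^2=o(n^{-4\gamma^*}).$$
By the definition of $\hat\phi$, we have $|\hat\phi-\tilde\phi|\le t_n$ and
$$|\hat\phi-\phi(f)|\le\max\big\{|\check\phi-\phi(f)|,\ (|\tilde\phi-\phi(f)|-t_n)_+\big\}.$$
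Part (b) follows. ∎

### Proof of Theorem 7.1

Fix a small $\delta>0$ and $\Gamma\ne0$ with $\operatorname{tr}\Gamma\ge(1-\delta)\mathfrak a_\beta\|\Gamma\|^{2\gamma}$. Choose $k$ so that $\|\Gamma\|^2/\epsilon_k^2\sim2(1-\delta)\lambda_n$. By (3.2),
$$\Delta:=\Lambda_k\operatorname{tr}\Gamma\ge\{1-o(1)\}(1-\delta)^{1+\gamma}(L'/L)^{2-4\gamma}\omega_n(f_0).$$

Let $E=\{|\hat\phi-\phi(f_0)|>\delta\Delta\}$. The hypothesis and Markov's inequality give $\mathbb P_{f_0}(E)\le e^{-\lambda_n(1-o(1))}$.

Fix $1<p<\min\{2,1/(1-\delta)\}$. For $x\ge-1$,
$$(1+x)^p\le1+px+\tfrac12p(p-1)x^2+C|x|^3 .$$
So Lemma A.1(d) gives $\log\mathbb E_{f_0}\mathcal L_\Gamma^p\le p(p-1)(1-\delta)\lambda_n\{1+o(1)\}$. By Hölder's inequality,
$$\mathbb P_{\pi_\Gamma}(E)\le(\mathbb E_{f_0}\mathcal L_\Gamma^p)^{1/p}\,\mathbb P_{f_0}(E)^{1-1/p}\le\exp\big[(p-1)\lambda_n\{1-\delta-1/p+o(1)\}\big]\to0 .$$

By Lemma A.1(b), with mixture probability tending to one, $|\hat\phi-\phi(f)|\ge\{1-\delta-o(1)\}\Delta$. Now let $\delta\to0$ and $L'\uparrow L$. ∎

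## Appendix B. Proof of Lemmas

### Proof of Lemma 3.1

The cubic term is truncated at three levels, following Kerkyacharian and Picard (1996) and Tchetgen et al. (2008). The point here is that everything other than $S(f)$ can be estimated at a polynomially faster rate.

For a power $j$ of $2^d$, let $g_j$ denote the average of a function $g$ over the $j$ dyadic cubes of equal size. Split the second process into $\lceil\log^2n\rceil$ groups. Split each group into four independent parts of intensity $\nu f$, with $\nu\asymp n/\log^3n$.

Fix a trial value $t\in[1/\ell,s]$. Then $\|f-f_j\|_\infty\lesssim j^{-t}$. Below, $\lessapprox$ hides powers of $\log n$, uniformly in $t$. Let $m\le k\le\bar k$ be the smallest powers of $2^d$ above $n^{1/(1+2t)}$, $n^{3/(2+8t)}$ and $n^{2/(1+4t)}$. Put $r=n^{-4t/(1+4t)}\asymp\bar k^{-2t}$ and $\delta=m^{-t}$. Then
$$m/\nu\lessapprox\delta^2,\qquad \delta\lesssim n^{-t/2},\qquad m/\sqrt{\bar k}\gtrsim n^{2t/3}.$$

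*One group.* From the first part form the histogram $\tilde f$ on $m$ cubes, truncated to $[M_*,M^*]$. Put $g=f-\tilde f$. With probability tending to one, $\|g\|_\infty\lessapprox\delta$. Condition on such an $\tilde f$. Taylor's formula gives
$$\phi(f)-S(f)=\int\{T(\tilde f)-w\tilde f^2\}+\int(c_1g+c_2g^2+c_3g^3)+O(\|g\|_\infty^4).$$
The $c_i$ are known, bounded and constant on the $m$ cubes. In particular $c_2=\frac12T''(\tilde f)-w$ satisfies $\|c_2\|_\infty\lessapprox n^{-t/2}$.

Replace the second integral by
$$\int\Big[c_1g_m+c_2g_{\bar k}^2+c_3\{g_k^3+3g_m(g_{\bar k}^2-g_k^2)\}\Big]. \tag{B.1}$$
By orthogonality of martingale increments, the resulting error is
$$\int(c_2+3c_3g_m)(f-f_{\bar k})^2+\int c_3\{(f-f_k)^3+3(f_k-f_m)(f-f_k)^2\}.$$
Including the Taylor remainder, the total bias is therefore
$$\lessapprox n^{-t/2}r+\delta k^{-2t}+\delta^4\lessapprox n^{-2t^2/3}r .$$

Estimate (B.1) without bias by replacing the factors in each product with histograms from different remaining parts, minus $\tilde f$. Each such factor has the form $g_j+e_j$, where $e_j$ is centered and
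$$\mathbb Ee_j(x)^2\le M^*j/\nu,\qquad \operatorname{Var}\int u\,e_j\le M^*\|u\|_2^2/\nu .$$
Expand each product. In each term apply the second inequality to one noise factor, conditionally on the others.

A triple product at resolutions $(j_1,j_2,j_2)$, with $j_1\le j_2$, then has variance $\lessapprox\nu^{-1}\{1+(\delta^2+j_1/\nu)j_2/\nu\}$. The linear and quadratic terms have variance $\lessapprox\nu^{-1}(1+n^{-t}\bar k/\nu)$. Since $k^2/n^3\asymp r^3$ and $r\le n^{-2t}$, the total variance is $\lessapprox n^{-1}+n^{-t}r^2$.

For large $n$, Chebyshev's inequality now shows that the error of one group is at most
$$\rho_t=n^{-t^2/2}r+n^{-1/2}e^{\sqrt{\log n}}$$
with probability at least $3/4$.

*Aggregation.* Let $\hat\Psi_t$ be the median over groups. By Hoeffding's inequality its error is at most $\rho_t$ outside a negligible event.

Compute $\hat\Psi_t$ for all multiples $t$ of $1/\log n$ in $[1/\ell,1/4]$. As in Lepski (1990), find the largest $t$ for which the intervals $[\hat\Psi_{t'}-\rho_{t'},\hat\Psi_{t'}+\rho_{t'}]$, $t'\le t$, have a common point. Let $\hat\Psi$ be such a point.

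Outside a negligible event, every interval with $t'\le s$ contains the target. The error is then at most $2\rho_{s'}$, where $s'$ is the last grid point not exceeding $s$. Finally, $\rho_{s'}\lesssim\rho_s$. ∎

### Proof of Lemma 3.2

The blocks contribute independently. For a Poisson process with intensity measure $\nu$,
$$\operatorname{Var}\sum_{i\ne j}q(X_i,X_j)=2\iint q^2\,d\nu\,d\nu+4\int\Big(\int q\,d\nu\Big)^2d\nu .$$
Take $d\nu=n|b|f^b\,dx$ and sum over blocks. The first terms give $\sigma_k^2\|q\|^2\{1+O(n^{-s/2})\}$. The second give $O(\|q\|^2/n)$, which is smaller by a factor $O(n/k)$. This proves (a).

The count $N_b$ in block $b$ is Poisson with mean at most one for large $n$. So deleting the blocks with $N_b>\log n$ changes $U_k(q)$ negligibly in $L_2$. Call the result $U'$. Each of its summands is bounded by a constant times
$$\ell\,k\,n^{-2}\log^2n\lesssim\sigma_ke^{-\sqrt{\log n}/3}.$$
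Part (b) now follows from (a) and Lindeberg's theorem.

For (c), put $\theta=\tau/(\sigma_k\|q\|)$. The bound on the summands and (a) give $\mathbb Ee^{\pm\theta(U'-\mathbb EU')}\le e^{\tau^2/2+o(1)}$. Conclude with the inequality $z_+^2\le\theta^{-2}e^{\theta z}$. ∎

### Proof of Lemma 3.3

Put $\eta=\epsilon^{1/(2\beta+d/2)}$, so that $\epsilon^{2\gamma}=\eta^{2\beta}=\epsilon\eta^{-d/2}$. Let $\rho$ be a smooth even probability density, supported in the unit ball, with nonnegative Fourier transform. Write $\rho_r=r^{-d}\rho(\cdot/r)$. For large constants $N$ and $D$, let
$$R=\frac1N\sum_{j=1}^N\rho_{2^jD\eta},\qquad \bar r=2^ND\eta .$$

Let $\chi:\Omega\to[0,1]$ be $\eta^{-1/2}$-Lipschitz, equal to zero within $\sqrt\eta$ of $\partial\Omega$, and equal to one beyond distance $2\sqrt\eta$. For small $\eta$, the values of $u=g-R*g$ on $\{\chi>0\}$ depend only on $g|_\Omega$. Define
$$A_1g=\chi(u-c\chi),\qquad c=\langle u,\chi\rangle/\|\chi\|_2^2,\qquad A=A_1/(1+\delta).$$

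The Fourier multiplier $1-\hat R$ lies in $[0,1]$, and $u\mapsto u-c\chi$ is an orthogonal projection. Hence $A_1$ is a contraction. It is clear that $A_1^*$ is bounded on $L_\infty$, that $A_11=0$, and that $\int A_1g=0$.

*The Hölder constant.* Let $[g]_\beta\le1$, and extend $g$ to $\mathbb R^d$ with the same constant. We have $\|g-\rho_r*g\|_\infty\le r^\beta$ and $\|\nabla(\rho_r*g)\|_\infty\le Cr^{\beta-1}$. So an increment of $g-\rho_r*g$ over a distance $t$ is at most
$$t^\beta\{1+C(t/r)^{1-\beta}\}\quad\text{if }r\ge t,\qquad\qquad 2t^\beta(r/t)^\beta\quad\text{if }r<t .$$
The terms $(t/r)^{1-\beta}$ and $(r/t)^\beta$ have bounded sums over the dyadic values of $r$. Averaging over the $N$ scales gives $[u]_\beta\le1+C/N$.

Also $\|u\|_\infty+|c|\le C\bar r^\beta$ and $[\chi]_\beta\le\eta^{-\beta/2}$. Therefore
$$[A_1g]_\beta\le1+C/N+C\bar r^\beta\eta^{-\beta/2}\le1+\delta$$
when $N$ is large and then $\eta$ is small. Moreover $A_1g$ vanishes within $\sqrt\eta$ of the boundary and is bounded by $C\bar r^\beta\le\frac12\eta^{\beta/2}$. Thus $Ag\in\mathcal G$.

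*The quadratic form.* Let $P$ average over the grid of cubes with side $1/\lceil1/(D\eta)\rceil$. Then
$$\|g\|_2^2-\|A_1g\|_2^2=\langle g,Bg\rangle+\int(1-\chi^2)(g-Pg)^2,$$
where $B$ is the symmetric kernel of the form
$$\int\chi^2\{2g\,(R*g)-(R*g)^2\}+\int(1-\chi^2)\{2g\,Pg-(Pg)^2\}+2c\langle u,\chi^3\rangle-c^2\|\chi^2\|_2^2 .$$
This kernel is bounded. The two integrals have Hilbert–Schmidt norm at most $C(D\eta)^{-d/2}$. The remaining part has rank at most two and bounded norm. Hence $\|B\|\le\delta\eta^{-d/2}$ when $D$ is large and $\eta$ is small.

The remainder is at most $C\sqrt\eta\,(D\eta)^{2\beta}\le\delta\eta^{2\beta}$ for small $\eta$. Finally, $A_1g$ and $g-Pg$ are unchanged when a constant is added to $g$. So is $\|g\|_2^2-\langle g,Bg\rangle$, by the identity above, and this means that $B1=1$. ∎

### Proof of Lemma A.1

(a) Put $g=f-f_0$ and $h=k^{-1/d}$. Then $\int_bg=0$ for each block and $\|g\|_\infty\lesssim h^\beta$. By Lemma C.1(c), $[g]_\beta\le L'$.

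Over distances $t\le\sqrt h$, the increments of $f_0$ are $O(t)=o(t^\beta)$. Over larger distances, the increments of $g$ are $O(h^\beta)=o(t^\beta)$. So $[f]_\beta\le L'+o(1)\le L$.

(b) Expand $T$ around $f_0$. The linear term is $O(h^{1+\beta})$, because $T'(f_0)$ is Lipschitz and $\int_bg=0$. The cubic remainder is $O(h^{3\beta})$. Both are $o(\Lambda_k)$, since $\Lambda_k\asymp h^{2\beta}$.

The quadratic term is $\Lambda_k\{\sum_bp_b\|G_b\|_2^2+o(1)\}$, where $p_b\asymp1/k$ and $\sum_bp_b=1$. The sum has mean $\operatorname{tr}\Gamma$ and variance $O(1/k)$.

(c) By the choice of sides,
$$\frac12\sum_b\mu_b^2=\frac{n^2L'^4}2\sum_b\frac{|b|\,h_b^{4\beta+d}}{\hat f_b^2}\sim\frac{n^2L'^4I(f_0)}{2k^{1+4s}}\sim\epsilon_k^{-2}.$$

(d) Since $\int_bg=0$, the variable $1+\xi_b^\Gamma$ is the prior average of $\prod_{X_i\in b}\{1+g(X_i)/f_0(X_i)\}$. Let $g$ and $g'$ be independent draws for $\Gamma$ and $\Gamma'$. The Poisson product formula and symmetry give
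$$\mathbb E\,\xi_b^\Gamma\xi_b^{\Gamma'}=\mathbb E\cosh\Big(n'\int_b\frac{gg'}{f_0}\Big)-1=\frac{\mu_b^2}2\{\langle\Gamma,\Gamma'\rangle+o(1)\}.$$
Here we used $\max_b\mu_b\to0$ and $\mathbb E\langle G,G'\rangle^2=\langle\Gamma,\Gamma'\rangle$.

Symmetry also gives $|\xi_b^\Gamma|\le\cosh(Ch^\beta N_b)-1$. On $\{N_b\le\log n\}$ this tends to zero uniformly. The complementary events contribute negligibly to the third moments. Hence $\sum_b\mathbb E|\xi_b^\Gamma|^3=o(\epsilon_k^{-2})$. ∎

### Proof of Lemma A.2

Put $r=\epsilon^{2\gamma}=\eta^{2\beta}$, with $\eta$ as in the proof of Lemma 3.3. All constants below depend only on $(\beta,d)$. By Lemma C.1(a), it suffices to consider affine rules $t_0+Y(q)$ with maximal risk at most $C_0^2r^2$.

The bias $\mathrm{bias}(\Gamma)$ of such a rule is at most $C_0r$ in absolute value. Comparing with $\Gamma=0$ gives $|\langle q,\Gamma\rangle-\operatorname{tr}\Gamma|\le2C_0r$ on $\mathcal K$. Also $\epsilon\|q\|\le C_0r$.

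Lemma C.1(c), with $m$ a small multiple of $1/\eta$, provides $\Gamma$ with $\operatorname{tr}\Gamma\ge3C_0r$ and $\|\Gamma\|\lesssim\epsilon$. For this $\Gamma$ we have $\langle q,\Gamma\rangle\ge C_0r$. Therefore $\epsilon\|q\|\ge c_1r$.

Let $P$ average over a grid of $m^d$ cubes, where $m\asymp1/\eta$ is now chosen so that $\epsilon\|P\|\le c_1r/2$. Put $Z=Y(q-P)$. By (C.1), $|\mathbb EZ|\lesssim r$ uniformly on $\mathcal K$. The standard deviation of $Z$ is of exact order $r$.

The regression coefficient of $Y(q)$ on $Z$ is
$$\varrho=\frac{\langle q,q-P\rangle}{\|q-P\|^2}\ge\frac29 .$$
So the error of the affine rule is $\varrho(Z-z_\Gamma)+e$. Here $e$ is centered and independent of $Z$, and $z_\Gamma=\mathbb EZ-\mathrm{bias}(\Gamma)/\varrho$ lies in an interval $[-C_1r,C_1r]$.

Let $\bar Z$ be the projection of $Z$ onto that interval. The rule $t_0+Y(q)-\varrho(Z-\bar Z)$ has error $\varrho(\bar Z-z_\Gamma)+e$. Since
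$$(Z-z_\Gamma)^2-(\bar Z-z_\Gamma)^2\ge(Z-\bar Z)^2,$$
its risk is smaller by at least $\varrho^2\mathbb E(Z-\bar Z)^2\ge cr^2$, at every $\Gamma$. ∎

### Proof of Lemma A.3

Put $a=2\gamma\,\mathfrak a_\beta\,\epsilon^{2\gamma-1}$. By concavity of $x\mapsto x^{2\gamma}$, every $\Gamma\in\mathcal K$ satisfies
$$\operatorname{tr}\Gamma\le(1-2\gamma)\mathfrak a_\beta\epsilon^{2\gamma}+a\|\Gamma\|.$$
Apply the minimax theorem of Appendix C to $\operatorname{tr}\Gamma-\langle q_0,\Gamma\rangle$, with $q_0$ in the weakly compact ball $\|q_0\|\le a$. We obtain a single $q_0$ in that ball such that
$$\|g\|_2^2-\langle g,q_0g\rangle\le(1-2\gamma)\mathfrak a_\beta\epsilon^{2\gamma}\qquad\text{for all }g\in\mathcal G .$$

Take $A,B$ from Lemma 3.3 with tolerance $\delta'$, and set $q=B+(1+\delta')^2A^*q_0A$. Then $q1=1$. For this $q$ the left side in Lemma A.3 is at most $\{(1+\delta')^2\mathfrak a_\beta+2\delta'\}\epsilon^{2\gamma}$.

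That left side is continuous in $q$ on $\{q1=1\}$, because $g$ may be centered and then $\|g\|_2^2\le d$. Choose $\delta'$ small and replace $q$ by a nearby member of $\mathcal Q$. ∎

## Appendix C. Technical Lemmas

We use the following form of the minimax theorem (Fan, 1953). Let $X$ be a compact convex subset of a Hausdorff topological vector space, and let $Y$ be convex. If $F(x,y)$ is concave and upper semicontinuous in $x$ and convex in $y$, then $\inf_y\max_xF=\max_x\inf_yF$.

**Lemma C.1.**

(a) *The constants $\mathfrak m_\beta$ and $\mathfrak a_\beta$ are positive and finite, and $\mathcal R^{\rm aff}(\epsilon)\lesssim\epsilon^{4\gamma}$.*

(b) *$\mathcal R(\epsilon)$ is the supremum of the Bayes risks of finitely supported priors on $\mathcal K$. It is also the infimum of the maximal risks of $[0,1]$-valued Lipschitz functions of finitely many $Y(q_i)$, where $(q_i)$ is an orthonormal basis of bounded kernels.*

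(c) *If the cubes $b$ partition $\Omega$ and $G_b\in\mathcal G$, then $\sum_bh_b^\beta G_b((\cdot-x_b)/h_b)1_b\in\mathcal G$. Consequently, for $\Gamma\in\mathcal K$ and each integer $m\ge1$, there is $\Gamma_m\in\mathcal K$ with $\operatorname{tr}\Gamma_m=m^{-2\beta}\operatorname{tr}\Gamma$ and $\|\Gamma_m\|=m^{-2\beta-d/2}\|\Gamma\|$.*

*Proof.* (a) Positivity holds because $\mathcal G\ne\{0\}$. If $P$ averages over a grid of $m^d$ cubes, then
$$\|P\|=m^{d/2},\qquad 0\le\operatorname{tr}\Gamma-\langle P,\Gamma\rangle\le d\,m^{-2\beta}. \tag{C.1}$$
Optimizing over $m$ bounds $\mathfrak a_\beta$, and also bounds the risk of $Y(P)$ for $\epsilon\le1$. For $\epsilon>1$ use the estimator $0$.

(b) By the Arzelà–Ascoli theorem, the closure $\bar{\mathcal K}$ of $\mathcal K$ in $C(\Omega^2)$ is compact. The risks of $[0,1]$-valued rules are equicontinuous on it, since the total variation distance is at most $\|\Gamma-\Gamma'\|/\epsilon$.

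Apply the minimax theorem to the probability measures on $\bar{\mathcal K}$ and the convex set of rules described in (b). These rules approximate every posterior mean in $L_2$, so the inner infimum is the Bayes risk. By equicontinuity, any prior may be replaced by a finitely supported prior on $\mathcal K$ at arbitrarily small cost. Thus the infimum in (b) is at most the supremum in (b). As $\mathcal R(\epsilon)$ lies between them, all three agree.

(c) If $x$ and $y$ lie in different cubes, each is within $|x-y|$ of the boundary of its own cube. So both function values are at most $\frac12|x-y|^\beta$ in absolute value, which gives the Hölder bound. The other conditions are immediate. For $\Gamma_m$, use the grid of $m^d$ cubes with i.i.d. symmetric $G_b$ of covariance $\Gamma$. ∎

## References

- Bickel, P. J. and Ritov, Y. (1988). Estimating integrated squared density derivatives: sharp best order of convergence estimates. *Sankhyā A* 50.
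- Birgé, L. and Massart, P. (1995). Estimation of integral functionals of a density. *Ann. Statist.* 23.
- Brown, L. D. and Low, M. G. (1996). A constrained risk inequality with applications to nonparametric functional estimation. *Ann. Statist.* 24.
- Brown, L. D. and Zhang, C.-H. (1998). Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. *Ann. Statist.* 26.
- Cai, T. T. and Low, M. G. (2005). Nonquadratic estimators of a quadratic functional. *Ann. Statist.* 33.
- Cleanthous, G., Georgiadis, A. G. and Lepski, O. V. (2024). Adaptive estimation of $\mathbb L_2$-norm of a probability density and related topics I. Lower bounds. arXiv:2405.16515.
- Donoho, D. L. and Low, M. G. (1992). Renormalization exponents and optimal pointwise rates of convergence. *Ann. Statist.* 20.
- Donoho, D. L. and Nussbaum, M. (1990). Minimax quadratic estimation of a quadratic functional. *J. Complexity* 6.
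- Efromovich, S. and Low, M. (1996). On optimal adaptive estimation of a quadratic functional. *Ann. Statist.* 24.
- Ermakov, M. S. (1990). Minimax detection of a signal in a Gaussian white noise. *Theory Probab. Appl.* 35.
- Fan, K. (1953). Minimax theorems. *Proc. Natl. Acad. Sci. USA* 39.
- Giné, E. and Nickl, R. (2008). A simple adaptive estimator of the integrated square of a density. *Bernoulli* 14.
- Ingster, Yu. I. and Suslina, I. A. (2003). *Nonparametric Goodness-of-Fit Testing under Gaussian Models.* Springer.
- Kerkyacharian, G. and Picard, D. (1996). Estimating nonquadratic functionals of a density using Haar wavelets. *Ann. Statist.* 24.
- Klemelä, J. (2006). Sharp adaptive estimation of quadratic functionals. *Probab. Theory Related Fields* 134.
- Laurent, B. (1996). Efficient estimation of integral functionals of a density. *Ann. Statist.* 24.
- Laurent, B. and Massart, P. (2000). Adaptive estimation of a quadratic functional by model selection. *Ann. Statist.* 28.
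- Lepski, O. V. (1990). On a problem of adaptive estimation in Gaussian white noise. *Theory Probab. Appl.* 35.
- Liu, L., Mukherjee, R., Robins, J. M. and Tchetgen Tchetgen, E. (2021). Adaptive estimation of nonparametric functionals. *J. Mach. Learn. Res.* 22.
- Mukherjee, R., Tchetgen Tchetgen, E. and Robins, J. (2015). Lepski's method and adaptive estimation of nonlinear integral functionals of density. arXiv:1508.00249.
- Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* 2.
- Robins, J., Li, L., Tchetgen Tchetgen, E. and van der Vaart, A. (2016). Asymptotic normality of quadratic estimators. *Stochastic Process. Appl.* 126.
- Sacks, J. and Strawderman, W. (1982). Improvements on linear minimax estimates. In *Statistical Decision Theory and Related Topics III*, Vol. 2. Academic Press.
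- Tchetgen, E., Li, L., Robins, J. and van der Vaart, A. (2008). Minimax estimation of the integral of a power of a density. *Statist. Probab. Lett.* 78.
- Tsybakov, A. B. (1998). Pointwise and sup-norm sharp adaptive estimation of functions on the Sobolev classes. *Ann. Statist.* 26.
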